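\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\hG}{\widehat G}
\newcommand{\bG}{\mathbf G}
\newcommand{\bc}{\mathbf c}
\newcommand{\pp}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Analyticity of the stochastic entropy]{Analyticity of the stochastic entropy for hyperbolic covers under arbitrary changes of metric}
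\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a regular cover of a closed manifold with Gromov hyperbolic deck group, we prove that the stochastic entropy is a real analytic function on the space of all bounded measurable Riemannian metrics. In negative curvature, we prove that the linear drift is $C^k$ along every $C^k$ family of metrics, $k\ge2$, and analytic along analytic families. Examples show that differentiability can fail for the entropy without hyperbolicity, and for the drift without the curvature assumption. On surfaces, the drift is not $C^\infty$ on any open set of negatively curved $C^k$ metrics.
\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $m\geq2$ and let $X\to M$ be a connected regular cover with deck group $\Gamma$. A Riemannian metric $g$ on $M$ lifts to $X$, where it defines a distance $d_g$, a Laplacian $\Delta_g$ and the kernel $p_g(t,x,y)$ of $e^{t\Delta_g}$. We study the dependence on $g$ of two asymptotic invariants of Brownian motion, due to Guivarc'h (\cite{Gu}) and Kaimanovich (\cite{K}):
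\begin{itemize}
\item the linear drift $\ell(g):=\lim_{t\to+\infty}\frac1t\int_X d_g(x,y)\,p_g(t,x,y)\,d\Vol_g(y)$;
\item the stochastic entropy $h(g):=\lim_{t\to+\infty}-\frac1t\int_X p_g(t,x,y)\ln p_g(t,x,y)\,d\Vol_g(y)$.
\end{itemize}
When no cover is specified, $X$ is the universal cover. We write $\Re^k(M)$ for the Banach manifold of $C^k$ metrics of negative sectional curvature.

Ledrappier and Shu (\cite{LS1}) proved that $\ell$ and $h$ are differentiable along $C^3$ conformal deformations of a negatively curved metric. In \cite{LS2} they treated general deformations: along a $C^k$ curve in $\Re^k(M)$, $k\geq 3$, the drift is $C^{k-2}$ and the entropy is $C^1$. To our knowledge these are the best regularity results available. It is pointed out in \cite{LS2} that higher derivatives of $h$ depend on the regularity of the Martin kernel in the metric, a problem left there for later work. Variation formulas for the drift on surfaces were recently obtained by Butt, Erchenko and Humbert (\cite{BEH}). More is known for random walks with fixed finite support on a hyperbolic group: after work of Ledrappier (\cite{L3}) and Mathieu (\cite{Ma}), Gou\"ezel (\cite{Go}) proved that the entropy and the escape rate are analytic in the transition probabilities.

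Let $\MM(M)$ be the set of measurable Riemannian metrics which lie between two smooth ones. It is an open cone in the Banach space $L^\infty(S^2T^*M)$. Each $g\in\MM(M)$ has a Dirichlet form and hence a heat kernel, so the definition of $h(g)$ makes sense. Our main result needs neither curvature assumptions nor smoothness of the metric.

\begin{theo}\label{thm-h}
If $\Gamma$ is Gromov hyperbolic, then $h$ is real analytic on $\MM(M)$.
\end{theo}

In particular, $h$ is real analytic on $\Re^k(M)$, and it is $C^k$ along any $C^k$ curve of continuous metrics. The Martin kernel and the harmonic measure are also analytic in $g$ (Theorem \ref{thm-Martin} and Remark \ref{rem-harm}). For the drift, we remove the loss of derivatives.

\begin{theo}\label{thm-l}
Let $\Lambda$ be open in a Banach space and let $g^\la$, $\la\in\Lambda$, be negatively curved metrics on $M$ such that $(\la,x)\mapsto g^\la(x)$ is $C^k$, $k\geq2$. Then $\la\mapsto\ell(g^\la)$ is $C^k$. In particular, $\ell$ is $C^k$ on $\Re^k(M)$. If $\Lambda\subset\R^N$, and $M$ and $(\la,x)\mapsto g^\la(x)$ are real analytic, then $\la\mapsto\ell(g^\la)$ is real analytic.
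\end{theo}

The order $k$ is optimal for families, since $\ell(c(\la)^{-2}g)=c(\la)\ell(g)$. By the two theorems, the ratio $h/\ell$, which gives the Hausdorff dimension of the exit measure up to normalization (\cite{L1}), has the same regularity as the family.

One might hope that $h$ is analytic for every cover, or that $\ell$ is as regular as $h$. Both statements are false.

\begin{theo}\label{thm-ex}
Let $S$ be a closed orientable surface of genus at least two.
\begin{itemize}
\item[i)] There is a closed aspherical $8$-manifold with an analytic family of analytic metrics $g_{a,b}$, $a,b>0$, such that $h(g_{a,b})=a+b+\max(a,b)$.
\item[ii)] On $S\times\mathbb S^2$, whose fundamental group is hyperbolic, there is an analytic curve of analytic metrics along which $\ell$ is not differentiable.
\item[iii)] For $2\le k<\infty$, $\ell$ is not $C^\infty$ on any nonempty open subset of $\Re^k(S)$.
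\end{itemize}
\end{theo}

(For random walks on braid groups, a non-analytic drift was found by Mairesse and Math\'eus, \cite{MM}.) We do not determine the exact order of differentiability of $\ell$ on $\Re^k(M)$, and we prove iii) only for surfaces. We also do not address the question, raised in \cite{LS1}, of whether the critical points of $h$ at fixed volume are locally symmetric.

Let us describe the proof of Theorem \ref{thm-h}. The logarithm $u_\xi$ of the Martin kernel with pole $\xi\in\pp X$ solves
\[
\Delta_g u_\xi+|du_\xi|_g^2=0.
\]
We regard this as a single equation for the equivariant family $(du_\xi)_{\xi}$, in a space of families which are H\"older continuous in $\xi$. Its linearization is the generator of the Brownian motion conditioned to converge to $\xi$. Ancona's inequality gives an explicit bounded right inverse of this operator, so the implicit function theorem applies. A similar construction inverts the Laplacian itself and controls the harmonic measure. The idea of obtaining all the Martin kernels at once from the implicit function theorem is Gou\"ezel's. His fixed point equation in \cite{Go} uses the finite support of the walk and the combinatorics of a word metric, and the differential equation takes its place here.

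For Theorem \ref{thm-l}, we differentiate the lengths of long geodesic segments and pass to the limit by interpolation. This is a finite-time form of the structural stability arguments used for the topological entropy (\cite{LMM,KKPW,Co}). The obstruction behind Theorem \ref{thm-ex} iii) is that the third differential of $\ell$ is singular along collinear triples of points, and these move with the metric.

Section 2 contains the potential theory that we need. In Section 3 we solve the two linear equations and deduce the analyticity of the Martin kernel. Section 4 treats distances and Busemann functions. The three theorems are proved in Section 5.

\section{Green functions and Martin kernels}

If $\Gamma$ is finite or virtually cyclic, then $X$ has at most linear volume growth and $h\equiv0$. So we assume, until Subsection \ref{sec-ex}, that $\Gamma$ is a non-elementary hyperbolic group.

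\subsection{Diffusions with measurable coefficients}

Fix $o\in X$ and a smooth reference metric on $M$ with injectivity radius larger than $20$. The symbols $d$, $B(x,r)$, $dx$, $\nabla$, $\Div$ and $\langle\cdot,\cdot\rangle$ refer to this metric. The space $(X,d)$ is Gromov hyperbolic. We denote its boundary by $\pp X$, and by $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$ the Gromov product, extended as usual to $\pp X$. Fix also a $\Gamma$-invariant set $Z\subset X$ with $Z/\Gamma$ finite, and an equivariant smooth partition of unity $(\chi_z)_{z\in Z}$ with $\chi_z$ supported in $B(z,1/2)$.

For $g\in\MM(M)$, define a function $\rho$ and a field $A$ of symmetric endomorphisms by $d\Vol_g=\rho\,dx$ and $\rho|df|_g^2=\langle A\nabla f,\nabla f\rangle$. The map $g\mapsto(A,\rho)$ is analytic for the $L^\infty$ norms, and
\[
\Delta_g=\rho^{-1}L,\qquad L:=\Div(A\nabla\,\cdot\,).
\]
Equations are understood weakly, and \emph{harmonic} means $L$-harmonic. Constants may depend on $g$ but not on points of $X\cup\pp X$. The sign $\asymp$ denotes equality up to such a multiplicative constant.

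Since $\Gamma$ is non-amenable, the bottom of the spectrum of $-L$ is positive (\cite{Br}). Thus $\bG:=(-L)^{-1}$ is bounded from $H^{-1}(X)$ to $H^1(X)$. We use the following standard facts on uniformly elliptic operators (see \cite{Sa}). The elliptic and parabolic Harnack inequalities and the De Giorgi estimates hold uniformly at bounded scales. The heat kernel $p=p_g$ is continuous, positive and symmetric. It is the transition density of a conservative diffusion $(\om_t)$, and
\begin{equation}\label{heat}
p(t,x,y)\leq \frac{C}{\min(t,1)^{m/2}}\exp\Big(-\frac tC-\frac{d(x,y)^2}{Ct}\Big),\qquad \E_x\sup_{s\leq1}d(x,\om_s)^2\leq C.
\end{equation}
If $w\in H^1_{\rm loc}(X)$ is continuous, grows at most linearly and satisfies $Lw=c\rho$, then Dynkin's formula and \eqref{heat} show that $w(\om_t)-ct$ is a martingale.

The kernel of $\bG$ with respect to $dx$ is the Green function $G=\int_0^\infty p\,dt$. Put $\hG:=\min(G,1)$. Then $\hG\asymp G$ at distances at least $1$. By Harnack's inequality, $\hG$ changes by a bounded factor when its arguments move by a bounded amount. There is $\sigma>0$ such that, for all $\e>0$,
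\begin{equation}\label{green}
\hG(x,y)\leq Ce^{-\sigma d(x,y)},\qquad \sum_{z\in Z}\hG(x,z)e^{-\e d(x,z)}\leq C_\e .
\end{equation}
The first bound follows from \eqref{heat}. The second, and the same bound for the integral over $X$, follow from $\int_{B(x,r)}G(x,y)\rho\,dy\leq\int_0^\infty\min(1,Ce^{Cr-t/C})\,dt\leq C'(1+r)$.

\subsection{Ancona's inequality and the Martin kernel}

The next theorem holds for any uniformly elliptic symmetric operator in divergence form with positive bottom of the spectrum, on a Gromov hyperbolic manifold of bounded geometry. See \cite{KL} for an account which covers general Dirichlet forms.

\begin{theo}[Ancona, \cite{An1,An2}]
If $y$ lies on a geodesic $[x,z]$, then $\hG(x,z)\asymp\hG(x,y)\hG(y,z)$.
\end{theo}

Consequently, if $q$ is within bounded distance of the three sides of a triangle $xyz$, then
\begin{equation}\label{tripod}
\frac{\hG(x,y)\hG(y,z)}{\hG(x,z)}\asymp\hG(y,q)^2,\qquad d(y,q)=(x|z)_y+O(1).
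\end{equation}
The following two lemmas are classical in negative curvature (\cite{AS,An1}). We include proofs for our setting.

\begin{lem}\label{lem-holder}
There is $\alpha>0$ such that, if $d(x,x')\leq5$ and $y,y'\notin B(x,7)$, then
\[
\Big|\frac{G(x',y)}{G(x,y)}-\frac{G(x',y')}{G(x,y')}\Big|\leq Ce^{-\alpha(y|y')_x}.
\]
\end{lem}

\begin{proof}
Let $\varphi=G(x',\cdot)/G(x,\cdot)$, which is bounded outside $B(x,7)$, and let $U_s=\{z:(z|y)_x>s\}$. The set $U_s$ does not meet $B(x,s)$, and it contains $y$ and $y'$ if $s<(y|y')_x$. So it suffices to find constants $R,c'>0$ such that
\begin{equation}\label{osc}
\osc_{U_s}\varphi\leq(1-c')\osc_{U_{s-R}}\varphi\qquad\text{for } 7+R\leq s<d(x,y).
\end{equation}
Let $q\in[x,y]$ be at distance $s$ from $x$, and put $k(z)=G(z,q)G(q,x)/G(z,x)$. We have $(z|x)_q=(s-(z|y)_x)^++O(1)$. By \eqref{tripod} and \eqref{green}, there are constants $C_1\ge1$ and $R>3$ such that, outside $B(q,1)$,
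\[
k\leq C_1\ \text{ on }U_{s-R},\qquad k\geq 1/C_1\ \text{ on }U_s,\qquad k\leq1/(2C_1)\ \text{ on }\pp U_{s-R}.
\]
Let $\psi$ be either $\varphi-\inf_{U_{s-R}}\varphi$ or $\sup_{U_{s-R}}\varphi-\varphi$. Since $G(x,\cdot)\psi$ is nonnegative and harmonic on $U_{s-R}\supset B(q,2)$, we have $\psi\geq c\psi(q)$ on $B(q,1)$. The function
\[
G(x,\cdot)\Big(\psi-\frac{c\psi(q)}{C_1}\Big(k-\frac1{2C_1}\Big)\Big)
\]
is harmonic on $U_{s-R}\setminus\overline{B(q,1)}$, is nonnegative on its boundary and tends to zero at infinity. Hence it is nonnegative, and $\psi\geq c\psi(q)/(2C_1^2)$ on $U_s$. Adding these inequalities for the two choices of $\psi$ gives \eqref{osc}.
\end{proof}

Therefore the \emph{Martin kernel} $K_\xi:=\lim_{y\to\xi}G(\cdot,y)/G(o,y)$ exists for every $\xi\in\pp X$. It is positive and harmonic, and we put $u_\xi:=\ln K_\xi$. Lemma \ref{lem-holder} remains true when $y$ or $y'$ is a boundary point $\xi$, the corresponding ratio being $K_\xi(x')/K_\xi(x)$.

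Given $x,z\in X$ and $\xi\in\pp X$, let $t=(z|\xi)_x$ and let $q$ be the point at distance $t$ from $x$ on a ray $[x,\xi)$. Ancona's inequality gives
\begin{equation}\label{proj}
d(x,z)=t+d(q,z)+O(1),\quad \hG(x,z)\asymp\hG(x,q)\hG(q,z),\quad \frac{K_\xi(z)}{K_\xi(x)}\asymp\frac{\hG(q,z)}{\hG(x,q)}.
\end{equation}

\begin{lem}\label{lem-unique}
Let $f$ be positive and harmonic on $X$, with $f(o)=1$. Suppose that, for every $s$, $f$ tends to zero at infinity outside $U_s:=\operatorname{int}\{z:(z|\xi)_o>s\}$. Then $f=K_\xi$.
\end{lem}

\begin{proof}
Let $f_r$ be the smallest nonnegative superharmonic function which dominates $f$ on $U_s\cap B(o,r)$. It is the Green potential of a measure carried by $\overline{U_s}$. As $r\to\infty$, $f_r$ increases to a superharmonic function $f_\infty\leq f$ which equals $f$ on $U_s$. The difference $f-f_\infty$ is nonnegative, subharmonic and tends to zero at infinity, so it vanishes. Hence $f(x)=\lim_r f_r(x)/f_r(o)$ lies between the infimum and the supremum of $G(x,\cdot)/G(o,\cdot)$ on $U_s$. Now let $s\to\infty$.
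\end{proof}

\section{Regularity of the Martin kernel and the harmonic measure}

In this section $g\in\MM(M)$ is fixed. We solve two linear equations along the leaves $X\times\{\xi\}$, in Banach spaces which are then used for all metrics close to $g$.

\subsection{Local estimates and function spaces}

By De Giorgi's theorem, there is $\theta_0\in(0,1)$ such that harmonic functions on $B(y,r)$ satisfy
\[
\int_{B(y,s)}|\nabla w|^2\leq C(s/r)^{m-2+2\theta_0}\int_{B(y,r)}|\nabla w|^2,\qquad s\leq r\leq1 .
\]
Fix $\theta\in(0,\theta_0)$. For a vector field $F$, a distribution $T$ and a function $w$, define
\begin{gather*}
[F]_x:=\sup r^{1-\theta-m/2}\|F\|_{L^2(B(y,r))},\qquad \{T\}_x:=\sup r^{1-\theta-m/2}\|T\|_{H^{-1}(B(y,r))},\\
|w|_x:=\sup_{B(x,2)}|w|+[\nabla w]_x .
\end{gather*}
The first two suprema are over $y\in B(x,1)$ and $0<r\leq1$. The space $H^{-1}(B)$ is the dual of $H^1_0(B)$ normed by $\|\nabla\phi\|_2$. We have $|ww'|_x\leq|w|_x|w'|_x$, and Morrey's lemma gives $\osc_{B(x,1)}w\leq C[\nabla w]_x$.

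\begin{lem}\label{lem-local}
The following estimates hold.
\begin{itemize}
\item[i)] $\{\Div F\}_x\leq[F]_x$, $\ \{f\}_x\leq C\|f\|_\infty$, and $\{\langle F,F'\rangle\}_x\leq C\sup_{y\in B(x,1)}[F]_y[F']_y$.
\item[ii)] If $\psi$ is harmonic on $B(x,2)$, then $\{\psi T\}_x\leq C\{T\}_x\sup_{B(x,2)}|\psi|$.
\item[iii)] If $Lw=T$ on $B(x,5)$, then $|w|_x\leq C\|w\|_{L^2(B(x,5))}+C\sup_{y\in B(x,3)}\{T\}_y$.
\item[iv)] For $z\in Z$, $|\bG(\chi_zT)|_x\leq C\,\hG(x,z)\{T\}_z$.
\end{itemize}
\end{lem}

\begin{proof}
i) Only the last bound needs proof. Let $B=B(y,r)$ be one of the balls in the definition, let $f=|\langle F,F'\rangle|\mathbf 1_B$, and let $N$ be the supremum on the right. The integral of $f$ over a ball of radius $s$ centered in $B$ is at most $Ns^{m-2+2\theta}$. A dyadic decomposition gives $\int f(b)d(a,b)^{2-m-\theta}db\leq CN$ for $a\in B$. Let $I$ be the integral operator on $B$ with kernel $d^{1-m}$. The kernel of $I^2$ is at most $Cd^{2-m-\theta}$, so $\|If\|_2^2\leq CN^2r^{m-2+2\theta}$. For $\phi\in C_c^\infty(B)$ we have $|\phi|\leq CI|\nabla\phi|$, whence $\int f|\phi|\leq C\|If\|_2\|\nabla\phi\|_2$.

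ii) Caccioppoli's inequality $\int\phi^2|\nabla\psi|^2\leq C\int\psi^2|\nabla\phi|^2$ shows that multiplication by $\psi$ has norm at most $C\sup|\psi|$ on $H_0^1(B)$, for any ball $B\subset B(x,2)$.

iii) This is Campanato's argument. Let $N$ be the supremum on the right, let $y\in B(x,2)$, and put $J(r)=\int_{B(y,r)}|\nabla w|^2$. Comparing $w$ with its harmonic replacement on $B(y,r)$ gives
\[
J(s)\leq C(s/r)^{m-2+2\theta_0}J(r)+CN^2r^{m-2+2\theta},\qquad s\leq r\leq1.
\]
The iteration lemma (\cite[Chapter III, Lemma 2.1]{Gi}) yields $J(s)\leq Cs^{m-2+2\theta}(J(1)+N^2)$. Caccioppoli's inequality bounds $J(1)$, and Morrey's lemma then bounds $\sup_{B(x,2)}|w|$.

iv) Let $w=\bG(\chi_zT)$. Both $\|\chi_zT\|_{H^{-1}(X)}$ and $\sup_y\{\chi_zT\}_y$ are at most $C\{T\}_z$. With iii), this settles the case $d(x,z)\leq10$. Otherwise $w$ is harmonic on $B(x,5)$, where $w(x')=T(\chi_zG(x',\cdot))$. By ii) and Harnack's inequality, $|w|\leq C\hG(x,z)\{T\}_z$ on this ball, and we apply iii) again.
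\end{proof}

Fix any $\beta$ with $0<\beta<\min(\alpha/2,\sigma)$. Given local seminorms $N_x$ and a family $f=(f_\xi)_{\xi\in\pp X}$, put
\[
\|f\|:=\sup_{x,\xi}N_x(f_\xi)+\sup_{x,\ \xi\neq\eta}e^{\beta(\xi|\eta)_x}N_x(f_\xi-f_\eta).
\]
A family is \emph{equivariant} if $\gamma_*f_\xi=f_{\gamma\xi}$ for all $\gamma\in\Gamma$. The condition $\|f\|<\infty$ defines three Banach spaces:
\begin{itemize}
\item $\DD$, the equivariant families of distributions, with $N_x=\{\cdot\}_x$;
\item $\FF$, the equivariant families of functions, with $N_x=|\cdot|_x$;
\item $\CC$, the families of functions with $f_\xi(o)=0$ and $\nabla f$ equivariant, with $N_x=[\nabla\cdot]_x$.
\end{itemize}
If $K_\xi$ and $K_\eta$ are renormalized to take the value $1$ at $x$, then Lemmas \ref{lem-holder} and \ref{lem-local} iii) give
\begin{equation}\label{Kloc}
|K_\xi^{\pm1}|_x\leq C,\qquad |K_\xi^{\pm1}-K_\eta^{\pm1}|_x\leq Ce^{-\alpha(\xi|\eta)_x}.
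\end{equation}
In particular $u=(u_\xi)$ belongs to $\CC$. It satisfies
\begin{equation}\label{riccati}
Lu+\langle A\nabla u,\nabla u\rangle=0.
\end{equation}

\subsection{The equation of the conditioned diffusion}

\begin{prop}\label{prop-cond}
There is a bounded linear map $\mathcal R:\DD\to\CC$ such that $v=\mathcal RT$ solves $Lv+2\langle A\nabla u,\nabla v\rangle=T$.
\end{prop}

\begin{proof}
For $z\in Z$, $\xi\in\pp X$ and a distribution $S$ with $\{S\}_z<\infty$, put
\[
V_{z,\xi}S:=-K_\xi^{-1}\,\bG(\chi_zK_\xi S).
\]
This does not depend on the normalization of $K_\xi$. Since $L(K_\xi v)=K_\xi(Lv+2\langle A\nabla u_\xi,\nabla v\rangle)$, it solves the required equation with right hand side $\chi_zS$. We define
\[
(\mathcal RT)_\xi:=\sum_{z\in Z}\big(V_{z,\xi}T_\xi-(V_{z,\xi}T_\xi)(o)\big).
\]
The series of gradients is equivariant, and it remains to estimate it.

Fix $x\in X$, and normalize all Martin kernels to be $1$ at $x$. Write $D=d(x,z)$, $t_\xi=(z|\xi)_x$ and
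\[
W_{z,\xi}:=\hG(x,z)K_\xi(z),\qquad E_{z,\xi}:=W_{z,\xi}\,e^{-\alpha t_\xi/2+\beta D}.
\]
Let $q_j$ be the point at distance $j$ from $x$ on $[x,\xi)$. If $j\leq t_\xi<j+1$, then \eqref{proj} gives $W_{z,\xi}\asymp\hG(q_j,z)^2$ and $D=j+d(q_j,z)+O(1)$. So, by \eqref{green},
\begin{equation}\label{sumE}
\sum_zE_{z,\xi}\leq C\sum_{j\geq0}e^{-(\alpha/2-\beta)j}\sum_z\hG(q_j,z)e^{-(\sigma-\beta)d(q_j,z)}\leq C.
\end{equation}

We first claim that
\begin{equation}\label{claim1}
[\nabla V_{z,\xi}S]_x\leq CW_{z,\xi}\,e^{-\alpha t_\xi}\{S\}_z .
\end{equation}
For $D\leq10$ this follows from Lemma \ref{lem-local} ii), iv) and \eqref{Kloc}. Let $D>10$ and $v=V_{z,\xi}S$. For $x'\in B(x,5)$,
\[
v(x')-v(x)=-(K_\xi S)(\chi_z\psi),\qquad \psi:=\frac{G(x',\cdot)}{K_\xi(x')}-G(x,\cdot).
\]
On $B(z,2)$ the function $\psi$ is harmonic, and $|\psi|\leq C\hG(x,z)e^{-\alpha t_\xi}$ by Lemma \ref{lem-holder}. By Lemma \ref{lem-local} ii), $|v-v(x)|$ is bounded on $B(x,5)$ by the right hand side of \eqref{claim1}. Since $K_\xi(v-v(x))$ is harmonic on that ball, Lemma \ref{lem-local} iii) and \eqref{Kloc} give \eqref{claim1}.

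Next, let $\eta\neq\xi$ and $n=(\xi|\eta)_x$. We claim that
\begin{equation}\label{claim2}
[\nabla(V_{z,\xi}S-V_{z,\eta}S)]_x\leq C(E_{z,\xi}+E_{z,\eta})e^{-\beta n}\{S\}_z .
\end{equation}
If $D\geq n$, this follows from \eqref{claim1}. Suppose $D<n$, so that $t_\xi=t_\eta+O(1)$. Summing the estimate of Lemma \ref{lem-holder} along geodesics issued from $x$, we obtain on $B(z,2)$
\[
|\ln K_\xi-\ln K_\eta|\leq C\sum_{0\le j\leq D+2}e^{-\alpha(n-j)}\leq Ce^{-\alpha(n-D)}.
\]
Hence $W_{z,\xi}\asymp W_{z,\eta}$, and $|K_\xi-K_\eta|\leq CK_\xi(z)e^{-\alpha(n-D)}$ on $B(z,2)$. Write
\[
V_{z,\eta}S-V_{z,\xi}S=K_\xi^{-1}\bG\big(\chi_z(K_\xi-K_\eta)S\big)+(K_\xi^{-1}-K_\eta^{-1})\bG(\chi_zK_\eta S).
\]
By Lemma \ref{lem-local} ii), iv) and \eqref{Kloc}, the left side of \eqref{claim2} is at most $CW_{z,\xi}e^{-\alpha(n-D)}\{S\}_z$. By \eqref{claim1} it is also at most $CW_{z,\xi}e^{-\alpha t_\xi}\{S\}_z$. The geometric mean of the two bounds gives \eqref{claim2}, because $\beta<\alpha/2$.

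Finally, $\{T_\xi-T_\eta\}_z\leq\|T\|e^{-\beta(n-D)}$. We apply \eqref{claim1} to $S=T_\xi$ and to $S=T_\xi-T_\eta$, and \eqref{claim2} to $S=T_\eta$. This gives
\[
[\nabla V_{z,\xi}T_\xi]_x\leq CE_{z,\xi}\|T\|,\qquad [\nabla(V_{z,\xi}T_\xi-V_{z,\eta}T_\eta)]_x\leq C(E_{z,\xi}+E_{z,\eta})e^{-\beta n}\|T\|.
\]
By \eqref{sumE}, $\|\mathcal RT\|\leq C\|T\|$. The series converges locally uniformly and in $H^1_{\rm loc}$, so the equation passes to the sum.
\end{proof}

\subsection{The leafwise Poisson equation}

Let $\FF_0=\{v\in\FF:v_{\xi_0}(o)=0\}$, where $\xi_0\in\pp X$ is fixed. In negative curvature, versions of the next proposition are deduced from a spectral gap in \cite{L2,H}.

\begin{prop}\label{prop-poisson}
The map $(v,c)\mapsto Lv+c\rho$ is an isomorphism from $\FF_0\times\R$ onto $\DD$.
\end{prop}

\begin{proof}
The map is bounded by Lemma \ref{lem-local} i). Suppose $Lv+c\rho=0$. Since $v_\xi(\om_t)+ct$ is a martingale and $v$ is bounded, $c=0$. The function $(x,\xi)\mapsto v_\xi(x)$ is continuous on the compact space $(X\times\pp X)/\Gamma$. By the strong maximum principle, some $v_\xi$ is identically equal to its maximum and some $v_\eta$ to its minimum. If $\xi\neq\eta$, then $(\xi|\eta)_x\to\infty$ as $x$ tends to a third boundary point, so these two constants agree. Hence $v=0$.

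Now let $T\in\DD$, and put $w_{\xi,\eta}:=-\sum_z\bG(\chi_z(T_\xi-T_\eta))$. We have
\[
(\xi|\eta)_z=(\xi|\eta)_x+d(x,z)-(z|\xi)_x-(z|\eta)_x+O(1).
\]
So Lemma \ref{lem-local} iv) gives
\[
|w_{\xi,\eta}|_x\leq C\|T\|e^{-\beta(\xi|\eta)_x}\sum_{\zeta\in\{\xi,\eta\}}\sum_z\hG(x,z)e^{-\beta(d(x,z)-2(z|\zeta)_x)}.
\]
By \eqref{proj}, the inner sum is at most $C\sum_je^{-(\sigma-\beta)j}\sum_z\hG(q_j,z)e^{-\beta d(q_j,z)}$, where now $q_j\in[x,\zeta)$. This is bounded by \eqref{green}. Thus
\[
|w_{\xi,\eta}|_x\leq C\|T\|e^{-\beta(\xi|\eta)_x},\qquad Lw_{\xi,\eta}=T_\xi-T_\eta,\qquad w_{\xi,\eta}+w_{\eta,\zeta}=w_{\xi,\zeta}.
\]
Choose an equivariant map $z\mapsto\eta_z$ from $Z$ to $\pp X$, and put $v_\xi:=\sum_z\chi_zw_{\xi,\eta_z}$. Then $v_\xi-v_\eta=w_{\xi,\eta}$ and $v\in\FF$. The distribution $S=T_\xi-Lv_\xi$ does not depend on $\xi$, so it descends to an element of $H^{-1}(M)$. On the closed manifold $M$ we can solve $L\psi+c\rho=S$, and $\psi\in\FF$ by Lemma \ref{lem-local} iii). Hence $T=L(v+\psi)+c\rho$, and we subtract a constant from $v+\psi$ to land in $\FF_0$.
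\end{proof}

\subsection{Analytic dependence on the metric}

We keep the spaces $\CC,\DD,\FF$ attached to $g$. Primes indicate objects attached to another metric $g'$.

\begin{theo}\label{thm-Martin}
There is a neighborhood $\mathcal V$ of $g$ in $\MM(M)$ with the following properties.
\begin{itemize}
\item[i)] For $g'\in\mathcal V$, the family $u'=(\ln K'_\xi)$ belongs to $\CC$, and $g'\mapsto u'\in\CC$ is real analytic.
\item[ii)] For $g'\in\mathcal V$, the map $(v,c)\mapsto L'v+c\rho'$ is an isomorphism from $\FF_0\times\R$ onto $\DD$, and its inverse is real analytic in $g'$.
\end{itemize}
\end{theo}

\begin{proof}
The operator in ii) depends linearly and continuously on $(A',\rho')$, so ii) follows from Proposition \ref{prop-poisson}. For i), consider
\[
\Psi(A',T):=L'(u+\mathcal RT)+\langle A'\nabla(u+\mathcal RT),\nabla(u+\mathcal RT)\rangle .
\]
By Lemma \ref{lem-local} i), $\Psi$ is a continuous polynomial map from $L^\infty\times\DD$ to $\DD$. By \eqref{riccati} and Proposition \ref{prop-cond}, $\Psi(A,0)=0$ and $\pp_T\Psi(A,0)={\rm Id}$. The analytic implicit function theorem gives an analytic solution $T(A')$ of $\Psi=0$ with $T(A)=0$.

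Put $v=\mathcal RT(A')$. By the chain rule, $f_\xi=K_\xi e^{v_\xi}$ is $L'$-harmonic, and $f_\xi(o)=1$. If $\mathcal V$ is small, Morrey's lemma gives $|v_\xi(z)|\leq\frac\sigma2(1+d(o,z))$. On the set where $(z|\xi)_o\leq s$, \eqref{proj} and \eqref{green} give $K_\xi(z)\leq C_se^{-\sigma d(o,z)}$. So $f_\xi$ tends to zero at infinity on that set. Lemma \ref{lem-unique}, applied to $g'$, shows that $f_\xi=K'_\xi$. Hence $u'=u+v$.
\end{proof}

\begin{remark}\label{rem-harm}
Let $\mathbf m'$ be a harmonic measure for $g'$, that is, a probability measure on $(X\times\pp X)/\Gamma$ invariant under the leafwise Brownian motion. If $f\in\FF$ and $f\rho'=L'v+c\rho'$, then integrating Dynkin's formula gives $\int f\,d\mathbf m'=c$. So $g'\mapsto\mathbf m'\in\FF^*$ is real analytic.
\end{remark}

\section{Variation of distances and Busemann functions}

Let $g^\la$ be as in Theorem \ref{thm-l}, with $k$ finite, and let $X$ be the universal cover. We work near $\la=0$, where the curvatures are at most $-\kappa^2<0$. Let $d_\la$ be the distance of $g^\la$, and let $b^\la_\xi(x):=\lim_{y\to\xi}(d_\la(x,y)-d_\la(o,y))$ be its Busemann function.

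\begin{lem}\label{lem-dist}
On some ball around $0$, the functions $\la\mapsto d_\la(x,y)/d_0(x,y)$, for $d_0(x,y)\geq1$, are $C^k$ with uniformly bounded derivatives, and their $k$-th derivatives are equicontinuous at every point. In the analytic case, they extend to uniformly bounded holomorphic functions on a fixed complex ball.
\end{lem}

\begin{proof}
Let $c:[0,T]\to X$ be the unit speed $g^0$-geodesic from $x$ to $y$, and let $E(s):\R^{m-1}\to\dot c(s)^\perp$ be a parallel orthonormal frame. Let ${\rm Exp}$ be the exponential map of a fixed smooth metric on $M$ (of $g^0$ in the analytic case). For small $w$ in $\mathcal W:=\{w\in W^{1,\infty}([0,T],\R^{m-1}):w(0)=w(T)=0\}$, the $g^\la$-length of the curve $s\mapsto{\rm Exp}_{c(s)}(E(s)w(s))$ has the form
\[
\LL(\la,w)=\int_0^T\Phi\big(e(s);\la,w(s),w'(s)\big)\,ds .
\]
Here $e(s)=(\dot c(s),E(s))$ is viewed in the compact frame bundle of $(M,g^0)$. The function $\Phi$ does not depend on $c$. Its derivatives of order at most $k$ in $(\la,w,w')$ are continuous in all the variables.

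Let $\mathcal W'$ be the space of distributions $f_0+f_1'$ with $f_i\in L^\infty$, with the quotient norm. The Euler--Lagrange map $\pp_w\LL$ is a $C^{k-1}$ map into $\mathcal W'$. By compactness, its derivatives have bounds and moduli of continuity independent of $c$. It vanishes at $(0,0)$. Its $w$-derivative there is the Jacobi operator $w\mapsto-w''+Qw$, where $Q(s)$ is symmetric and $\kappa^2\leq Q\leq C$.

This operator has an inverse $\mathcal W'\to\mathcal W$ bounded independently of $T\geq1$. Indeed, reflection and convolution with $\frac12e^{-|s|}$ solve $-w_1''+w_1=f_1'$ with $\|w_1\|_{\mathcal W}\leq C\|f_1\|_\infty$. It remains to solve $-w_2''+Qw_2=f$, where $f=f_0+(1-Q)w_1$. The maximum principle for $|w_2|^2$ gives $\|w_2\|_\infty\leq\kappa^{-2}\|f\|_\infty$. The equation then bounds $w_2''$, and hence $w_2'$.

The implicit function theorem now gives critical points $w_\la$ for $\la$ in a ball independent of $c$. The map $\la\mapsto w_\la\in\mathcal W$ is $C^{k-1}$, with bounds and moduli independent of $c$. The corresponding curve is $C^2$, because $\Phi$ is strictly convex in $w'$. Nearby curves with the same endpoints are reparametrized graphs, so this curve is a reparametrized $g^\la$-geodesic. Geodesics between two points of $X$ are unique, and therefore $d_\la(x,y)=\LL(\la,w_\la)$. Since $w_\la$ is critical,
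\[
\pp_\la d_\la(x,y)=\int_0^T(\pp_\la\Phi)(e;\la,w_\la,w_\la')\,ds .
\]
The integrand is $C^{k-1}$ in $\la$ with uniform bounds and moduli, which proves the first statement. In the analytic case, $\Phi$ extends holomorphically in $(\la,w,w')$ to a fixed complex neighborhood of $0$, and the same argument applies in the complexified spaces.
\end{proof}

We will use the following interpolation inequality. If $f$ is $C^k$ on the ball $B$ of center $\la$ and radius $r$ in a Banach space, then for $j\leq k$,
\begin{equation}\label{interp}
\|D^jf(\la)\|\leq C_k\Big(r^{-j}\sup_B|f|+r^{k-j}\sup_B\|D^kf-D^kf(\la)\|\Big).
\end{equation}
It follows from Taylor's formula, since the homogeneous parts of a polynomial of degree $k$ are controlled by its supremum on a ball.

\begin{lem}\label{lem-buse}
Define $f^\la_\xi$ as $\sum_z b^\la_\xi(z)\chi_z$ minus its value at $o$. If $\beta$ is small enough, then $\la\mapsto f^\la$ is a bounded $C^{k-1}$ map from a ball $\Lambda_1$ around $0$ to $\CC$. It is analytic in the analytic case.
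\end{lem}

\begin{proof}
Fix a large constant $R$. Let $d(x,x'),d(y,y')\leq R$, and let $n=d(x,y)$ be large. Put
\[
\delta(\la)=d_\la(x,y)-d_\la(x',y)-d_\la(x,y')+d_\la(x',y').
\]
By Rauch's comparison theorem, the mixed second derivative of $d_\la$ on $X\times X$ has norm at most $\kappa/\sinh(\kappa d_\la)$. Hence $|\delta|\leq Ce^{-cn}$. By Lemma \ref{lem-dist}, $\|\delta\|_{C^k}\leq Cn$. On a smaller ball, \eqref{interp} with $r=e^{-cn/k}$ gives $\|\delta\|_{C^{k-1}}\leq Cne^{-cn/k}$. Therefore
\[
\|\delta\|_{\mathcal B}\leq Ce^{-c'n},\qquad\text{where }\mathcal B:=C^{k-1,1/2}(\Lambda_1).
\]
In the analytic case, let $\mathcal B$ be the space of bounded holomorphic functions on a small complex ball. The same estimate then follows from the two constants theorem.

Let $y_j$ be the point at distance $j$ from $x$ on $[x,\xi)$. By telescoping, $b^\la_\xi(x')-b^\la_\xi(x)$ is bounded in $\mathcal B$, and it differs from $d_\la(x',y_j)-d_\la(x,y_j)$ by $O(e^{-c'j})$ in $\mathcal B$ for large $j$. The rays $[x,\xi)$ and $[x,\eta)$ stay $R$-close up to time $(\xi|\eta)_x$. So replacing $\xi$ by $\eta$ changes $b^\la_\xi(x')-b^\la_\xi(x)$ by $O(e^{-c'(\xi|\eta)_x})$ in $\mathcal B$. Since $\nabla f_\xi^\la=\sum_z(b^\la_\xi(z)-b^\la_\xi(x))\nabla\chi_z$ for any $x$, these uniform bounds show that $\la\mapsto f^\la\in\CC$ is $C^{k-1,1/2}$, respectively analytic, when $\beta\leq c'$.
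\end{proof}

\section{Proof of the main theorems}

\subsection{The stochastic entropy}

Fix a metric, with spaces $\CC,\DD,\FF$ and a neighborhood $\mathcal V$ as in Theorem \ref{thm-Martin}. We now drop the primes and let $g$ vary in $\mathcal V$. For $f\in\CC$, define $\bc_g(f)\in\R$ by
\[
Lf=Lv+\bc_g(f)\rho,\qquad v\in\FF_0 .
\]
By Theorem \ref{thm-Martin} ii), $g\mapsto\bc_g\in\CC^*$ is real analytic. We write $\E$ for the expectation for the $g$-Brownian motion started at $o$.

\begin{lem}\label{lem-speed}
For $f\in\CC$, $\xi,\eta\in\pp X$ and $t\geq1$,
\[
\big|\E\max\big(f_\xi(\om_t),f_\eta(\om_t)\big)-t\,\bc_g(f)\big|\leq C\|f\|\sqrt t .
\]
\end{lem}

\begin{proof}
The function $w=f_\xi-v_\xi$ satisfies $Lw=\bc_g(f)\rho$ and $|w(x)-w(y)|\leq C\|f\|(1+d(x,y))$. So $w(\om_t)-t\,\bc_g(f)$ is a martingale. By \eqref{heat}, its increments over time at most one have variance at most $C\|f\|^2$. As $|v|\le C\|f\|$, the $L^2$ norm of $f_\xi(\om_t)-t\,\bc_g(f)$ is at most $C\|f\|\sqrt t$. The same holds for $\eta$.
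\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-h}]
Let $u^g\in\CC$ be the logarithm of the Martin kernel of $g\in\mathcal V$. By Theorem \ref{thm-Martin}, it suffices to prove that the limit defining $h(g)$ exists and that
\begin{equation}\label{h-formula}
h(g)=-\bc_g(u^g).
\end{equation}
For smooth metrics this is Kaimanovich's formula (\cite{K}). We identify $h$ with the speed in the Green metric, as is done for random walks in \cite{BHM}.

Fix $\xi\neq\eta$. By \eqref{proj}, $K_\xi\geq c\,\hG(o,\cdot)$, and the two functions are comparable wherever $(\cdot|\xi)_o$ is bounded. Since $\min((y|\xi)_o,(y|\eta)_o)$ is bounded,
\[
-\ln\hG(o,y)=\max\big(-u^g_\xi(y),-u^g_\eta(y)\big)+O(1).
\]
By Lemma \ref{lem-speed}, $-\frac1t\E\ln\hG(o,\om_t)\to-\bc_g(u^g)$.

Let $H_t=-\E\ln p(t,o,\om_t)$. For $t\geq1$ the kernel $p$ is bounded, and the parabolic Harnack inequality gives $p(t,o,y)\leq C\int_{t+1}^{t+2}p(s,o,y)\,ds$. Hence $p(t,o,\cdot)\leq C\hG(o,\cdot)$, and $H_t\geq-\E\ln\hG(o,\om_t)-C$. Conversely, $\hG(o,\cdot)e^{-\e d(o,\cdot)}$ is integrable for every $\e>0$, so Jensen's inequality gives
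\[
H_t\leq-\E\ln\hG(o,\om_t)+\e\,\E\, d(o,\om_t)+C_\e .
\]
Since $\E\,d(o,\om_t)\leq Ct$ for $t\ge1$, \eqref{h-formula} follows.
\end{proof}

\subsection{The linear drift}\label{sec-drift}

\begin{proof}[Proof of Theorem \ref{thm-l}]
Take the spaces and the neighborhood $\mathcal V$ attached to $g^0$, with $\beta$ as in Lemma \ref{lem-buse}. We separate the metric which drives the diffusion from the one which measures distances. For $g\in\mathcal V$ and $\la\in\Lambda_1$, put
\[
F(g,\la):=\bc_g(f^\la),\qquad F_t(g,\la):=\frac1t\E\big(d_\la(o,\om_t)\mathbf 1_{\{d_0(o,\om_t)\geq1\}}\big).
\]
For fixed $\xi\neq\eta$, hyperbolicity gives
\[
d_\la(o,\cdot)=\max(b^\la_\xi,b_\eta^\la)+O(1)=\max(f^\la_\xi,f^\la_\eta)+O(1),
\]
uniformly in $\la$. By Lemma \ref{lem-speed}, $F_t(g,\cdot)\to F(g,\cdot)$ uniformly on $\Lambda_1$. In particular $\ell(g^\la)=F(g^\la,\la)$. The map $\la\mapsto g^\la\in L^\infty$ is $C^k$, respectively analytic. The analytic case now follows from Lemma \ref{lem-buse}, and it remains to show that $F$ is $C^k$.

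By Lemma \ref{lem-buse}, both $F$ and $\pp_gF$ are $C^{k-1}$. So every derivative of $F$ of order $k-1$ which involves $\pp_g$ is $C^1$. The remaining one, $\pp_\la^{k-1}F=\bc_g(\pp_\la^{k-1}f^\la)$, has a continuous derivative in $g$. We only have to show that $\pp_\la^kF$ exists and is jointly continuous.

Let $\varpi_\la(r)$ be the modulus of equicontinuity at $\la$ given by Lemma \ref{lem-dist}. Then $\pp_\la^kF_t(g,\cdot)$ has modulus $F_t(g,0)\varpi_\la(r)$ at $\la$, and all derivatives of order at most $k$ are bounded uniformly in $t\geq1$. Apply \eqref{interp} to $F_t-F_s$, let $s,t\to\infty$, and then let $r\to0$. This shows that these derivatives converge at every point. By bounded convergence, $F(g,\cdot)$ is $C^k$, its derivatives are the limits of those of $F_t(g,\cdot)$, and $\pp^k_\la F(g,\cdot)$ has modulus $F(g,0)\varpi_\la(r)$ at $\la$. Finally, \eqref{interp} gives, for $g'$ near $g$ and small $r$,
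\[
\|\pp_\la^kF(g',\la')-\pp_\la^kF(g,\la)\|\leq C\big(\varpi_\la(\|\la'-\la\|)+r^{-k}\|\bc_{g'}-\bc_g\|+\varpi_\la(r)\big).
\]
This proves joint continuity.
\end{proof}

\subsection{Failure of differentiability}\label{sec-ex}

Recall that the Brownian motion on the hyperbolic plane $\HH$ of curvature $-1$ has drift $1$ and entropy $1$. Almost surely, it is at time $t$ within $o(t)$ of the point at distance $t$ on its limiting ray.

\begin{proof}[Proof of Theorem \ref{thm-ex} i)]
We use a torus bundle of Kuga type. Let $\mathcal O\subset M_2(\R)$ be an order in an indefinite quaternion division algebra over $\mathbb Q$. Let $\Gamma_0$ be a torsion-free subgroup of finite index in its group of units of norm one. Then $\Gamma_0$ is a cocompact lattice in $SL_2(\R)$. The action $w\mapsto\gamma_1w\gamma_2^{-1}$ of $\Gamma_0^2$ preserves the lattice $\mathcal O$, and is isomorphic to the action on $\R^4=\R^2\otimes\R^2$.

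Identify $\HH$ with the positive symmetric matrices of determinant one, with the action $P\mapsto\gamma P\gamma^{T}$. The eigenvalues of $P^{-1}P'$ are then $e^{\pm d_\HH(P,P')}$. On $X=\HH\times\HH\times\R^4$, with coordinates $(P_1,P_2,w)$, put
\[
g_{a,b}=a^{-1}g_\HH\oplus b^{-1}g_\HH\oplus\langle(P_1\otimes P_2)^{-1}dw,dw\rangle .
\]
The group $\Gamma_0^2\ltimes\mathcal O$ acts freely, properly and cocompactly by isometries. The volume is a constant multiple of the product measure, and the Laplacian is $a\Delta_1+b\Delta_2+\sum(P_1\otimes P_2)_{ij}\pp_{w_i}\pp_{w_j}$.

Let $(Y_t,w_t)$ be the Brownian motion started at $(I,I,0)$. Then $Y_t=(P_1(t),P_2(t))$ is a pair of independent hyperbolic Brownian motions run at speeds $a$ and $b$. Given the path $Y$, the vector $w_t$ is centered Gaussian with covariance $C_t=2\int_0^tP_1(s)\otimes P_2(s)\,ds$. Writing $H$ for differential entropy,
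\[
H(Y_t,w_t)=(a+b)t+o(t)+H(w_t\,|\,Y_t).
\]
For $s\le t$, let $\overline P_1(s)$ be the point at distance $as$ on the ray from $I$ through $P_1(t)$. Define $\overline P_2(s)$ in the same way with $b$. The matrix $\overline C_t=2\int_0^t\overline P_1\otimes\overline P_2\,ds$ is a function of $Y_t$, with eigenvalues $2\int_0^te^{(\pm a\pm b)s}ds$. Hence
\[
\tfrac12\ln\det\overline C_t=\tfrac12(a+b+|a-b|)t+O(\ln t)=\max(a,b)t+O(\ln t).
\]
Let $R_t=\sup_{s\leq t}\sum_id_\HH(P_i(s),\overline P_i(s))$, so that $e^{-R_t}\overline C_t\leq C_t\leq e^{R_t}\overline C_t$. By the ray approximation and the convexity of the distance, $R_t/t\to0$ almost surely. Since $R_t/t$ is bounded in $L^2$ for $t\ge1$, we get $\E R_t=o(t)$.

Conditioning on the whole path gives
\[
H(w_t\,|\,Y_t)\geq\tfrac12\E\ln\det C_t+O(1)=\max(a,b)t+o(t).
\]
For the reverse bound, apply Jensen's inequality with the probability density proportional to $(\det\overline C_t)^{-1/2}(1+|\overline C_t^{\,-1/2}w|)^{-5}$. This gives $H(w_t\,|\,Y_t)\leq\frac12\ln\det\overline C_t+\frac52\E R_t+O(1)$.
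\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ex} ii)]
Let $g_S$ be a hyperbolic metric on $S$, let $\varphi:\mathbb S^2\to[-1,1]$ be the height function, and put $g^\la=e^{2\la\varphi}g_S\oplus g_{\mathbb S^2}$. On $\HH\times\mathbb S^2$, the distance is $e^{-|\la|}d_\HH+O(1)$. The spherical component $y_t$ of the Brownian motion is an ergodic diffusion with invariant density proportional to $e^{2\la\varphi}$. The other component is an independent hyperbolic Brownian motion evaluated at time $\int_0^te^{-2\la\varphi(y_s)}ds$. Therefore
\[
\ell(g^\la)=e^{-|\la|}\,\frac{2\la}{\sinh2\la},
\]
which is not differentiable at $0$.
\end{proof}

\subsection{Failure of smoothness for the drift on surfaces}

\begin{proof}[Proof of Theorem \ref{thm-ex} iii)]
Suppose that $\ell$ is $C^\infty$ near some $g\in\Re^k(S)$. We may assume that $g$ is smooth.

\emph{Step 1: a distribution which is smooth in the parameter.} For $n\in C^k(S)$ close to $1$, let $F(n)$ be the drift of the $g$-Brownian motion measured with the distance of $n^2g$, as in Subsection \ref{sec-drift}. In dimension two, $g$ and $n^2g$ have the same operator $L$. The function $\rho/\Vol(g)-n^2\rho/\Vol(n^2g)$ has integral zero on $S$, so it lies in $L\FF$. It follows that $\Vol(n^2g)\bc_{n^2g}=\Vol(g)\bc_g$. Hence $F(n)=\ell(n^2g)\Vol(n^2g)/\Vol(g)$ is $C^\infty$ near $1$.

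Choose smooth functions $\varphi_1,\dots,\varphi_N$ whose differentials span every cotangent space of $S$. For $\la$ in a small ball $\Lambda\subset\R^N$, put $n_\la=\exp\sum\la_i\varphi_i$, $g^\la=n_\la^2g$ and
\[
B_\la(f_1,f_2,f_3):=D^3F(n_\la)(n_\la f_1,n_\la f_2,n_\la f_3).
\]
This is a $C^\infty$ family of bounded trilinear forms on $C^k(S)$. By Fourier expansion in charts, a bounded trilinear form defines a distribution on $S^3$ of order at most $q:=3k+7$. We obtain a distribution $B$ on $\Lambda\times S^3$ such that
\begin{equation}\label{order}
\text{every derivative of $B$ in $\la$ has order at most $q$.}
\end{equation}

\emph{Step 2: a formula for $B$.} Let $c$ be a unit speed $g^\la$-geodesic segment, $\nu$ its unit normal, and $R$ the Gauss curvature of $g^\la$. In Fermi coordinates $(s,w)$, the length of a graph for the metric $(1+\sum\e_if_i)^2g^\la$ is
\[
\int\Big(1+\sum\e_if_i\Big)\sqrt{J^2+w'^2}\,ds,\qquad J=1-\tfrac12Rw^2-\tfrac16(\pp_\nu R)w^3+O(w^4).
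\]
The $\e_i$-derivative at $0$ of the critical graph is the solution $w_i$ of $w_i''+Rw_i=\pp_\nu f_i$ which vanishes at the endpoints. Differentiating the critical value once in each of $\e_1,\e_2,\e_3$ at $0$ gives
\begin{equation}\label{third}
\int\Big(\sum_{\rm cyclic}\big[(\pp_\nu^2f_1)w_2w_3+f_1(w_2'w_3'-Rw_2w_3)\big]-(\pp_\nu R)w_1w_2w_3\Big)ds .
\end{equation}
Let $\GG(s,s')>0$ be the Green function of $-\pp_s^2-R$ on the complete geodesic. It decays exponentially in $|s-s'|$, as does its first derivative, uniformly in $c$. Replace $w_i$ in \eqref{third} by
\begin{equation}\label{wi}
w_i(s)=-\int_\R\GG(s,s')\,\pp_\nu f_i(c(s'))\,ds'.
\end{equation}
The difference is a Jacobi field which decays exponentially away from the endpoints, so \eqref{third} changes by $O(1)$. The integrand becomes a continuous function $I(\la,\dot c(s))$.

Take the arc length measure on the unit tangent vectors of the $g^\la$-segment $[o,\om_t]$, projected to $S$. Divide it by $t$, take its expectation, and integrate in $d\la$ over $\overline\Lambda$. Let $\mu$ be a weak limit of these measures as $t\to\infty$. It is a finite measure on pairs $(\la,v)$, invariant under the geodesic flows, and it projects to $F(n_\la)d\la\neq0$. By Subsection \ref{sec-drift}, applied with parameter $n\in C^3(S)$, the third derivatives of $F_t$ converge to those of $F$. So
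\[
\int\chi(\la)B_\la(f_1,f_2,f_3)\,d\la=\int\chi(\la)I(\la,v)\,d\mu(\la,v).
\]
By \eqref{third}, \eqref{wi} and the density of sums of product functions, $B(\phi)$ is a sum of integrals of derivatives of $\phi$ of order at most $4$ against finite measures. By the invariance of $\mu$, the part of order $4$ is
\begin{equation}\label{top}
\int d\mu\int_{[0,1]\times\R^2}\sum_{\rm cyclic}\GG_{12}\GG_{13}\,(\pp_{\nu_1}^2\pp_{\nu_2}\pp_{\nu_3}\phi)\big(\la,c(s_1),c(s_2),c(s_3)\big)\,ds_1ds_2ds_3,
\end{equation}
where $\dot c(0)=v$ and $\GG_{ij}=\GG(s_i,s_j)$.

\emph{Step 3: collinear triples.} Fix a small $\e>0$. Let $\Sigma\subset\Lambda\times S^3$ be the embedded hypersurface of points $(\la,x_1,x_2,x_3)$ such that $x_2$ is interior to a $g^\la$-segment $[x_1,x_3]$ of length less than $\e$. Choose $(\la,v)$ in the support of $\mu$ with $\la\in\Lambda$. After relabelling, $\pp_\nu\varphi_1\neq0$ along a short initial segment of the geodesic of $v$. Three points of this segment give a point $y_0\in\Sigma$. The solution of $w''+Rw=\pp_\nu\varphi_1$ which vanishes at $x_1$ and $x_3$ does not vanish at $x_2$, by the maximum principle. So $\pp_{\la_1}$ is transverse to $\Sigma$ at $y_0$.

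Near $y_0$ we can therefore write $\Sigma=\{\tau=0\}$, where $\tau=\la_1-\psi$ and $\psi$ is a smooth function of the other variables. Let $\chi\geq0$ be a cutoff supported in this neighborhood, with $\chi(y_0)>0$. Choose $a\in C_c^\infty(\R)$ with $a^{(q+4)}(0)=1$, and put
\[
\phi_r:=r^4\chi\,a^{(q)}(\tau/r)=r^{4+q}\chi\,\pp_{\la_1}^q\big(a(\tau/r)\big).
\]
Integration by parts in $\la_1$ and \eqref{order} give $B(\phi_r)=O(r^4)$ as $r\to0$.

On the other hand, the derivatives of $\phi_r$ of order at most $3$ tend to zero uniformly. Those of order $4$ are bounded and converge pointwise to $\chi\mathbf 1_\Sigma\,(d\tau)^{\otimes4}$. Put $\zeta_i=\pp_{\nu_i}\tau$. By \eqref{top} and dominated convergence,
\begin{equation}\label{zero}
0=\int d\mu\int\chi\mathbf 1_\Sigma\,P\,ds_1ds_2ds_3,\qquad P:=\zeta_1\zeta_2\zeta_3\big(\GG_{12}\GG_{13}\zeta_1+\GG_{12}\GG_{23}\zeta_2+\GG_{13}\GG_{23}\zeta_3\big).
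\end{equation}

\emph{Step 4: the integral in \eqref{zero} is positive.} Two distinct geodesics of $X$ meet at most once. By Fubini's theorem, three points chosen on three given lifts of $c$ are almost never distinct and collinear, unless the three lifts coincide. So, up to a null set, the triples contributing to \eqref{zero} are those with $s_2$ between $s_1$ and $s_3$ and $|s_1-s_3|<\e$. If $c$ is closed, this condition is understood modulo its primitive period. In that case, summing over the translates of $s_2$ and $s_3$ replaces $\GG$ in $P$ by the periodic Green function, to which the argument below applies as well.

The covector $d\tau$ annihilates the variations of $(x_1,x_2,x_3)$ through collinear triples, and it does not vanish on $T(S^3)$. So it vanishes on the directions tangent to $c$, the $\zeta_i$ are not all zero, and $\sum\zeta_iY(s_i)=0$ for every solution of $Y''+RY=0$ between $s_1$ and $s_3$. Taking $Y$ which vanishes at $s_3$, and then at $s_1$, we find that $\zeta_1\zeta_2<0$ and $\zeta_3\neq0$. Taking $Y=\GG(\cdot,s_3)$, we obtain
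\[
P=-\zeta_1\zeta_2\zeta_3^2\,\GG_{33}\Big(\GG_{12}-\frac{\GG_{13}\GG_{32}}{\GG_{33}}\Big).
\]
The last factor is the Green function with a Dirichlet condition at $s_3$, evaluated at two points on the same side of $s_3$. It is positive, so $P>0$. By the choice of $y_0$, the contributing parameters with $\chi>0$ have positive measure. This contradicts \eqref{zero}.
\end{proof}

\end{document}
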